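\documentclass[11pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ul}{\underline{\lambda}}
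\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\step}[2]{\medskip\noindent\textit{\textbf{Step #1:} #2}}

\begin{document}
\title{Multi-parameter polynomial ergodic theorem for nilpotent actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper proves that polynomial ergodic averages of one function over rectangles converge almost everywhere as the sides tend to infinity independently, whenever the transformations generate a nilpotent group. The number of sides, the step and the polynomials are arbitrary, and the function may lie in any $L^p$ with $2\le p<\infty$. This settles the linear case of the multi-parameter Furstenberg--Bergelson--Leibman conjecture. The main ingredients are an elimination of variables which uses the shorter variables only through positivity, and square root cancellation for complete polynomial sums in representations of nilpotent groups.
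\end{abstract}

\tableofcontents

\section{Introduction}

Birkhoff's theorem has been extended in two classical directions. The first allows several independent lengths of averaging, and is due to Dunford \cite{Dun} and Zygmund \cite{Zyg}. Here and below $T_1,T_2,\ldots$ are invertible measure-preserving transformations of a $\sigma$-finite space $X$, and $[N]=\{1,\ldots,N\}$.

\begin{thm}\label{thm-dz}
If $1<p<\infty$ and $f\in L^p(X)$, then the averages of $f(T_1^{n_1}\cdots T_k^{n_k}x)$ over $[N_1]\times\cdots\times[N_k]$ converge almost everywhere as $\min_iN_i\to\infty$.
\end{thm}

The second direction replaces linear orbits by polynomial ones. It was opened by Bourgain \cite{Bou88,Bou89} and taken to groups of step two by Ionescu, Magyar, Mirek and Szarek \cite{IMMS}.

\begin{thm}\label{thm-imms}
Suppose that $T_1,\ldots,T_\ell$ generate a nilpotent group of step at most two, and that $P_1,\ldots,P_\ell\in\ZZ[n]$. If $1<p<\infty$ and $f\in L^p(X)$, then the averages of $f(T_1^{P_1(n)}\cdots T_\ell^{P_\ell(n)}x)$ over $[N]$ converge almost everywhere.
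\end{thm}

Our focus is the common generalization of these averages. For $P_1,\ldots,P_\ell\in\ZZ[n_1,\ldots,n_k]$ and $N\in\NN^k$ put
\begin{equation}\label{averages}
A_Nf(x)=\frac1{N_1\cdots N_k}\sum_{n\in[N_1]\times\cdots\times[N_k]}f\bigl(T_1^{P_1(n)}\cdots T_\ell^{P_\ell(n)}x\bigr).
\end{equation}
The Furstenberg--Bergelson--Leibman conjecture \cite{BL}, in the multi-parameter form given by Bourgain, Mirek, Stein and Wright \cite[Conjecture 1.22]{BMSW}, predicts almost everywhere convergence of such averages for nilpotent groups and products of bounded functions. Its linear case is the case of one function. Our first result establishes that case.

\begin{thm}\label{thm-main}
Suppose that $T_1,\ldots,T_\ell$ generate a nilpotent group. Let $k\ge1$ and $P_1,\ldots,P_\ell\in\ZZ[n_1,\ldots,n_k]$. If $2\le p<\infty$ and $f\in L^p(X)$, then $A_Nf(x)$ converges for almost every $x$ as $\min_iN_i\to\infty$. In particular this holds for all bounded functions on a probability space.
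\end{thm}

The second result is the accompanying maximal inequality.

\begin{thm}\label{thm-max}
Under the same assumptions, for $2\le p\le\infty$,
\begin{equation}
\Bigl\|\sup_{N\in\NN^k}|A_Nf|\Bigr\|_{L^p(X)}\le C\norm{f}_{L^p(X)},
\end{equation}
where $C$ depends only on $k$, the step of the group and the largest degree of the polynomials.
\end{thm}

\begin{rmk}
Both statements fail for $p=1$, already along the squares \cite{BM}. We do not obtain the range $1<p<2$, and we do not treat prime variables or several functions.
\end{rmk}

The closest earlier results, and the ideas we borrow, are the following.
\begin{enumerate}
\item Bourgain's method was carried over to the primes by Wierdl \cite{Wie} and to the primes $x^2+ny^2$ by Fornal \cite{For}. The latter paper, whose introduction points to the linear case of the conjecture, was our starting point. See \cite{Mir} for a survey.
\item Averages in several parameters were treated for one transformation in \cite{BMSW}, and the commutative theory was taken further in \cite{HKLMSW}. To our knowledge, Theorem \ref{thm-main} was open for non-commuting transformations even with two parameters and step two.
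\item In step two, \cite{IMW,IMMS} use high powers of $T^*T$ and a descent along the central series. Both devices enter our Weyl inequality. The adelic description of major arcs follows Tao \cite{Tao}.
\item The continuous multi-parameter theory is due to Ricci and Stein \cite{RS}. From Stein and Street \cite{SS} we take the idea of giving every monomial its own scale. Section \ref{sec-lp} is a version of their Littlewood--Paley argument, which goes back to \cite{NSW}.
\item Grouping denominators into blocks is in the spirit of Bourgain's first proof for the squares \cite{Bou88}. Reading off weights of sheaves from second moments is a method of Katz \cite{Kat}.
\end{enumerate}

We now describe the strategy. Suppose that $N_1\ge\cdots\ge N_k$. The circle method in $n_k$ saves a power of $N_k$, which cannot be summed over $N_1$. Moreover, an operator of small norm cannot be moved across a supremum of averages with which it does not commute. We therefore use cancellation only in the longest remaining variable. The shorter variables stay on the outside, where they act as a positive operator.

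The inner operator still depends on the shorter variables, through the directions in which it averages. We show that, apart from a small error, it sees only the ratios $n_i/N_i$ and the residues of the $n_i$ to small moduli. These residues cannot all be fixed at once, because the least common multiple of the moduli may exceed $N_k$. So we split the moduli into blocks and apply the triangle inequality. This is affordable if the complete sums of conductor $q$ have size about $q^{-1/2}$ in mean square, and we prove that they do. For prime $q$ the proof uses the integrality of weights in Deligne's theory, which upgrades any power saving to a square root saving.

\subsection{Structure of paper}
Section \ref{sec-tools} contains notation and a Weyl inequality. Sections \ref{sec-major} and \ref{sec-minor} treat major and minor arcs, and Section \ref{sec-lp} gives the Littlewood--Paley decomposition. Theorem \ref{thm-max} is proved in Section \ref{sec-max} and Theorem \ref{thm-main} in Section \ref{sec-conv}. Appendix \ref{appendix} collects what we need from algebraic geometry.

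\section{Group theory tools}\label{sec-tools}

\subsection{Notation}
\begin{enumerate}
\item We fix the step $s$ and a base $b\in(1,2]$, and all logarithms are to base $b$. The constants $C,c>0$ may change from line to line. They may depend on $s$, $b$, degrees, numbers of variables and the auxiliary groups and maps below. They never depend on the system, the scales, or the parameters $Q,K\ge2$. We write $\EE$ for averages and $e(x)=e^{2\pi ix}$. Unlabelled norms of functions are $L^2$ norms.

\item A \emph{system} is a measure-preserving action on $X$ of $\mathbf G=\exp\mfn$, where $\mfn$ is a finite-dimensional nilpotent Lie algebra over $\QQ$ of step at most $s$. Group elements act by $\gamma f=f\circ\gamma^{-1}$. Finitely supported kernels act by linearity, so their product is convolution. A map $g$ into $\mathbf G$ is \emph{polynomial} if $\log g$ is.

It suffices to treat $\EE_ng(n)f$ for polynomial $g$. Indeed, the free nilpotent group on $\ell$ generators acts through the $T_i$ and embeds in its rational Mal'cev completion $\mathbf G$. The induced action of $\mathbf G$ lives on countably many copies of $X$, one of which carries the original action.

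\item A $C^1$ function on $\RR^m$ has \emph{complexity} $Q$ if it is supported in $[-Q,Q]^m$ and has $C^1$ norm at most $Q$. We fix a smooth probability density $\zeta$ on $[-1,1]$ and put $\zeta_K(x)=K\zeta(Kx)$. For $V\in\mfn$, $T\ge1$ and a function $\chi$ on $\RR$, let
\[
\chi[V,T]=\sum_{t\in\ZZ}\Bigl(\int_{t/T}^{(t+1)/T}\chi\Bigr)\exp(tV),\qquad M_{V,j}f=\sup_{T\ge b^j}\frac1T\sum_{|t|\le T}|\exp(tV)f|.
\]
The operator $M_{V,j}$ is bounded on $L^2$ by the maximal ergodic theorem. If $\chi$ has complexity $Q$ and $\int\chi=0$, then the multiplier of $\chi[V,T]$ at $|\xi|\le\frac12$ is at most $\min(\norm\chi_1,Q^CT|\xi|,Q^C/T|\xi|)$. Hence, for $T\ge1$,
\begin{equation}\label{lp-one}
\sum_{l\ge0}\norm{\chi[V,b^lT]f}^2\lesssim(1+\norm\chi_1)^2\log Q\,\norm f^2.
\end{equation}

\item Let $\mfg$ be the free nilpotent Lie algebra of step $s$ on $X_1,\ldots,X_\nu$. Complete these to a basis $X_1,\ldots,X_m$ by iterated brackets, in order of length. The \emph{weight} $w_\alpha\in\ZZ_{\ge0}^\nu$ counts the generators in $X_\alpha$. On the group $G$ we use the coordinates $x=\exp(x_1X_1)\cdots\exp(x_mX_m)$.

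We divide each bracket of length $l$ by $M^{l-1}$ for a suitable integer $M$. Then the group operations, and the polynomial maps into $G$ used below, have integer coefficients. So $G(R)$ makes sense for every commutative ring $R$. We put $\Gamma=G(\ZZ)$, $\Gamma(q)=\ker(\Gamma\to G(\ZZ/q\ZZ))$ and $\GG=G(\RR)\times G(\Zh)$. Homomorphisms $G(\QQ)\to\mathbf G$ are denoted by $\rho$.

For $E\subset[\nu]$ we have $G=H_E\rtimes G_E$. Here $G_E$ is spanned by the $X_\alpha$ whose weight is supported in $E$, and $H_E$ by the other $X_\alpha$.

\item A \emph{scale} is a vector $\lambda\in\ZZ_{\ge0}^\nu$. We put $\lambda_\alpha=w_\alpha\cdot\lambda$ and $\ul=\min\lambda_\alpha$. The map
\[
\iota_\lambda(\gamma)=\bigl((b^{-\lambda_\alpha}\gamma_\alpha)_\alpha,\gamma\bigr)
\]
is a homomorphism $\Gamma\to\GG$. A \emph{symbol} of complexity $Q$ is a function $\kappa=\phi\otimes a$ on $\GG$ such that $\phi$ has complexity $Q$ and $a$ is a sum of at most $Q$ functions, each bounded by $Q$ and with a period at most $Q$. Its \emph{kernel} is $\kappa_\lambda=b^{-\sum\lambda_\alpha}\,\kappa\circ\iota_\lambda$. We write $\chi(X_\alpha)$ for the measure $\chi(t)dt$ on the line $\exp(tX_\alpha)$ in $G(\RR)$.

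\item The \emph{conductor} of an irreducible representation of $G(\Zh)$ is the least $q$ for which it factors through $G(\ZZ/q\ZZ)$. The central idempotent $\se_q$ projecting onto conductor $q$ has period $q$ and is bounded by $q^m$. Let
\[
\Phi_K(x)=\prod_\alpha\zeta_K(x_\alpha),\qquad \se_{\le K}=\sum_{q\le K}\se_q,\qquad \Pi_K=\Phi_K\otimes\se_{\le K},\qquad P_{K,\lambda}=(\Pi_K)_\lambda.
\]

\item For operators $T^u$ indexed by a probability space, $\norm T$ is the least constant such that $\EE_u\norm{T^uv}^2\le\norm T^2\norm v^2$ for all $v$. Symbols, and measures on $G(\RR)$ or $G(\Zh)$, are regarded as convolution operators on $L^2$. By amenability, the norm in the regular representation dominates the norm in every unitary representation. In particular, pushing forward by a homomorphism does not increase it.

\item Given $G$, a degree $d$ and a number of variables $r$, let $G^+$ be free on generators $X_{\alpha\beta}$, where $\alpha\le\nu$, $\beta\in\ZZ_{\ge0}^r$ and $|\beta|\le d$. Define $\tau_\omega:G\to G^+$ by $\tau_\omega X_\alpha=\sum_\beta\omega^\beta X_{\alpha\beta}$. Every family $\rho_\omega$ for which the $\rho_\omega X_\alpha$, $\alpha\le\nu$, are polynomials of degree at most $d$ has the form $\rho^+\tau_\omega$.

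When $\omega$ ranges over $|\omega_l|\le R_l=b^{j_l}$, we put $\lambda^+_{\alpha\beta}=\lambda_\alpha+\beta\cdot j$ and $u=(\omega/R,\omega)\in\RR^r\times\Zh^r$. Then $\iota_{\lambda^+}\tau_\omega=\tau_u\iota_\lambda$, where $\tau_{(t,y)}=\tau_t\times\tau_y$.

\item A kernel $\sigma$ on $\Gamma$ is \emph{$\eta$-negligible} at scale $\lambda$ if it is supported in a box $\prod[-T_\alpha,T_\alpha]$ with $T_\alpha\ge b^{\lambda_\alpha}$, and $|\sigma|\le\eta/\prod T_\alpha$. In that case
\begin{equation}\label{negligible}
|\rho(\sigma)f|\le\eta\,M_{\rho X_1,j}\cdots M_{\rho X_m,j}f\qquad\text{for all }j\le\ul.
\end{equation}
\end{enumerate}

\subsection{Essential approximations}

\begin{lem}\label{lem-riemann}
Let all symbols and functions below have complexity $Q$, and let $W$ be a multiple of all their periods. In each statement, $\approx$ means that the difference is $Q^C\eta$-negligible, provided that $\eta\le1$.
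\begin{enumerate}[label=(\alph*)]
\item With $\eta=b^{-\ul}$, we have $\kappa_\lambda\kappa'_\lambda\approx(\kappa*\kappa')_\lambda$. For $\kappa$ on $G^+$ we have $\kappa_{\lambda^+}\tau_\omega(\kappa'_\lambda)\approx(\kappa*\tau_u\kappa')_{\lambda^+}$, and likewise in the opposite order.
\item With $\eta=Wb^{-\lambda_\alpha}$, we have $\kappa_\lambda\,\chi[WX_\alpha,b^{\lambda_\alpha}/W]\approx(\kappa*\chi(X_\alpha))_\lambda$.
\item With $\eta=b^{-l}+b^{l-\ul}$, we have $(\phi\otimes a)_\lambda(\Phi_1\otimes a')_{(l,\ldots,l)}\approx(\phi\otimes(a*a'))_\lambda$.
\item Suppose that $\phi(xx')=\Psi(x)\bar\phi(x')$ for $x\in H_E$ and $x'\in G_E$, where $\Psi(x)=\prod\chi(x_\alpha)$ and $\int\chi=1$. Suppose that $\lambda^\flat$ agrees with $\lambda$ on $E$, and that $\lambda^\flat_\alpha\ge l$ and $\lambda_\alpha-\lambda_\alpha^\flat\ge l$ for $\alpha\in[\nu]\setminus E$. With $\eta=Wb^{-l}$,
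\[
(\phi\otimes a)_\lambda\approx\Bigl(\prod_{\exp X_\alpha\in H_E}\chi[WX_\alpha,b^{\lambda_\alpha}/W]\Bigr)(\phi\otimes a)_{\lambda^\flat}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
For every kernel $\sigma$ we have $\kappa_\lambda\sigma=(\kappa*\iota_\lambda\sigma)_\lambda$, and similarly on the other side. In (a) and (c), split the sum over the support of $\sigma$ into residue classes modulo a product of two periods. In (b) no splitting is needed. The periodic factors are now constant, and what remains is a Riemann sum of a function with Lipschitz constant $Q^C$ and mesh at most $Q^C\eta$.

In (d), the bracket is supported on $H_E\cap\Gamma(W)$, where it is a normalized copy of $\Psi$ at scale $\lambda$, up to a relative error $Q^C\eta$. At a point $xx'$ the convolution is a sum over one coset of this group, inside a box of scale $\lambda^\flat$. On that set $a$ and $\bar\phi$ are constant, and the bracket is constant up to the same error. The remaining sum is a Riemann sum for $\int\Psi=1$.
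\end{proof}

The major arcs are
\[
\mathfrak M(K,T)=\{\xi\in\RR/\ZZ:\norm{q\xi}_{\RR/\ZZ}\le K/T\text{ for some }q\le K\}.
\]
Let $\Pi_K^0=\Phi_{K^2}\otimes\prod_\alpha\sum_\theta e(\theta z_\alpha)$, where $z\in G(\Zh)$ and $\theta$ runs over the fractions modulo $1$ with denominator at most $K$. Its kernel is an ordered product of functions of the single elements $\exp X_\alpha$. Suppose that $\ul\ge C\log K$. By Poisson summation,
\begin{equation}\label{multiplier}
\text{the $\alpha$-th multiplier is $O(1)$, and equals $1+O(1/K)$ on $\mathfrak M(K,b^{\lambda_\alpha})$.}
\end{equation}
If $\kappa$ has complexity $Q\le K$, then convolving it with $\Pi_K^0$, $\Pi_K$ or their adjoints, on either side, changes it by at most $Q^C/K$.

\begin{lem}\label{lem-norm}
Fix $A\ge1$. If the symbols $\kappa^u$ have complexity $Q$ and $\ul\ge C\log Q$, then $\norm{\kappa_\lambda}\lesssim\norm\kappa+Q^{-A}$. In particular $\norm{P_{K,\lambda}}\lesssim1$ when $\ul\ge C\log K$.
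\end{lem}

\begin{proof}
Let $\Pi^0=\Pi^0_K$, with $K$ a large power of $Q$. Define $\mathcal I:\ell^2(\Gamma)\to L^2(\GG)$ by
\[
\mathcal If(z)=b^{-\sum\lambda_\alpha/2}\sum_\gamma\Pi^0(z\,\iota_\lambda(\gamma)^{-1})f(\gamma).
\]
The kernel of $\mathcal I^*\mathcal I$ is $((\Pi^0)^**\Pi^0)_\lambda$, so $\norm{\mathcal I}\lesssim1$ by Lemma \ref{lem-riemann}(a) and \eqref{multiplier}. The kernel of $\mathcal I^*\kappa^u\mathcal I$ is $((\Pi^0)^**\kappa^u*\Pi^0)_\lambda$, which differs from $\kappa^u_\lambda$ by a $Q^{-A}$-negligible kernel.
\end{proof}

\subsection{A Weyl inequality}
In this subsection $\mfg$ is any rational nilpotent Lie algebra graded by $\ZZ_{\ge0}^\nu\setminus\{0\}$. The \emph{degree} of a weight is the sum of its entries. Each variable is attached to one of $\nu$ lengths $N_1,\ldots,N_\nu$, so monomials have weights too. A polynomial map $h$ is \emph{homogeneous} if in $\log h$ the coefficient of every monomial has the weight of that monomial. It is \emph{generating} if these coefficients generate $\mfg$. We write $\partial_vF(n)=F(n)^{-1}F(n+v)$.

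\begin{lem}\label{lem-diff}
Let $h$ be homogeneous and generating, and let $\mfg_d$ be the layer of highest degree $d$. Let
\[
F=h(n^{(1)})^{-1}h(n^{(2)})\cdots h(n^{(2L-1)})^{-1}h(n^{(2L)})
\]
with $L$ large. For coordinate vectors $v_1,\ldots,v_d$ we have
\[
\partial_{t_dv_d}\cdots\partial_{t_1v_1}F=\exp\bigl(t_1\cdots t_d\,\Lambda(v_1,\ldots,v_d)\bigr),
\]
where $\Lambda(v_1,\ldots,v_d)$ is a constant whose weight is that of the product of the $d$ variables. These constants span $\mfg_d$.
\end{lem}

\begin{proof}
The logarithm of the left-hand side is homogeneous, has degree at most $d$, and vanishes when some $t_i=0$. So it has the stated form. Put $\vartheta=F^{-1}dF$. The terms linear in $t_1$ show that $\Lambda$ is the derivative of $\vartheta(v_1)$ in the directions $v_2,\ldots,v_d$. The $\mfg_d$-component of $\vartheta(v_1)$ is a form of degree $d-1$, so its values lie in the span of the $\Lambda$. Finally, $h(0)=1$ and the values of $h$ generate a Zariski dense subgroup. Hence $F$ is dominant for large $L$, and $\vartheta$ is surjective at some point.
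\end{proof}

\begin{lem}\label{lem-weyl}
Let $h$ be homogeneous and generating, and let $V\in\mfg$ have weight $w$. Let $0<\delta\le\frac12$ and $\min N_i\ge\delta^{-C}$. Let each variable run over an arithmetic progression in $[-N_i,N_i]$, where $N_i$ is its length. Let $\sm$ be the sum of the elements $h(n)$, divided by the product of the lengths of all variables.

Suppose that $\pi$ is a unitary representation of $\exp\mfg$, and that the spectral measure of a unit vector $v$ under $\pi(\exp V)$ does not charge $\mathfrak M(\delta^{-C},N^w)$. Then $\norm{\pi(\sm)v}\le\delta$.
\end{lem}

\begin{proof}
Choose a homogeneous basis containing $V$, and use exponential coordinates. Multiply each basis vector of degree $l$ by $M(M')^{-l}$ for suitable integers $M,M'$. Then the group law and $h$ have integer coefficients, and $V$ is an integer multiple of a basis vector. We may replace $V$ by that basis vector.

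We prove the claim for representations of the group $\Gamma$ of integer points, by induction on $d$. After disintegration, $Z=\Gamma\cap\exp\mfg_d$ acts by a character $z\mapsto e(\theta\cdot z)$. Suppose that $\norm{\pi(\sm)v}>\delta$. Then all the progressions have difference $O(1/\delta)$, and $\langle\pi(\sm^*\sm)^Lv,v\rangle\ge\delta^{2L}$.

The last expression is an average of $\langle\pi(F(n))v,v\rangle$. Apply Cauchy--Schwarz in the variables $v_1,\ldots,v_{d-1}$ in turn. Each application replaces $F$ by $\partial_{t_iv_i}F$, and the range by its intersection with a translate. By Lemma \ref{lem-diff}, the sum in the variable $v_d$ is then a geometric series. Therefore, for some $q\lesssim1/\delta$ and a proportion $\delta^C$ of the tuples $t$,
\[
\norm{q\,t_1\cdots t_{d-1}\,\theta\cdot\Lambda}_{\RR/\ZZ}\le\delta^{-C}/N_{i},
\]
where $N_i$ is the length of $v_d$. Apply Vinogradov's lemma \cite[Lemma 3.2]{GT} to each $t_l$ in turn, pigeonholing the denominators. Since the $\Lambda$ span $\mfg_d$, we obtain $q\le\delta^{-C}$ such that
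\begin{equation}\label{central}
\norm{q\theta_\alpha}_{\RR/\ZZ}\le\delta^{-C}N^{-w_\alpha}\qquad\text{for all basis vectors of degree }d.
\end{equation}
If $V\in\mfg_d$, this contradicts the hypothesis.

Otherwise, let $\pi'$ be left translation on the functions satisfying $f(xz)=e(\theta\cdot z)f(x)$ for $z\in Z$. Then $Z$ acts trivially in $\pi\otimes\pi'$. Let $v'$ be the unit vector proportional to $e(\theta\cdot x_Z)$ times the indicator of $\{|x_\alpha|\le N^{w_\alpha}\text{ in degrees below }d\}$. Take $\gamma\in\Gamma(q)$ with $|\gamma_\alpha|\le\epsilon N^{w_\alpha}$, where $\epsilon$ is a power of $\delta$. On this box, $(\gamma x)_\alpha-x_\alpha$ is a multiple of $q$ of size $O(\epsilon N^{w_\alpha})$. So \eqref{central} gives
\begin{equation}\label{almost-invariant}
\norm{\pi'(\gamma)v'-v'}\lesssim\delta^{-C}\epsilon+\epsilon^{1/2}.
\end{equation}

Split the range of $n$ into $\delta^{-C}$ products of short progressions with differences divisible by $q$. By \eqref{almost-invariant}, $\pi'(h(n))v'$ is constant up to $\delta^2$ on each of them, if they are short enough. So one piece $\sm'$ of $\sm$ satisfies $\norm{(\pi\otimes\pi')(\sm')(v\otimes v')}\ge\delta^{C_1}$.

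Next, average \eqref{almost-invariant} over $\gamma=\exp(qtV)$ with a smaller $\epsilon$. This shows that $v'$ is within $\delta^{2C_1}$ of a vector with spectrum in $\mathfrak M(\delta^{-C_2},N^w)$. Note that $\mathfrak M(K,T)-\mathfrak M(K',T)\subset\mathfrak M(2KK',T)$. Hence, if the constant in the lemma is large, $v\otimes v'$ is within $\delta^{2C_1}$ of a vector to which the inductive hypothesis applies with $\delta^{2C_1}$ in place of $\delta$. This is a contradiction.
\end{proof}

\section{Major arc analysis}\label{sec-major}

From now on $G$ is free. We call $h(n,y)$, with $n\in\ZZ$ and $y\in\ZZ^r$, a \emph{curve family} if it has integer coefficients, is generating, satisfies $h(0,y)=1$, and is homogeneous for a grading in which the generators are homogeneous. For $y\in\Zh^r$, let $h^y$ be the law of $h(n,y)$ with $n$ uniform in $\Zh$. Put
\[
S(q)=\norm{(h^y*\se_q)_y}.
\]
Thus $S(q)^2$ is the largest norm of $\EE\,\pi(\tilde h)$ over irreducible $\pi$ of conductor $q$, where $\tilde h(n,n',y)=h(n',y)^{-1}h(n,y)$. The map $\tilde h$ is again homogeneous and generating.

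\begin{thm}\label{thm-sqrt}
For every curve family and every $\epsilon>0$,
\[
S(q)\lesssim q^{-c}\qquad\text{and}\qquad\sum_{q\le Q}S(q)^2\lesssim_\epsilon Q^\epsilon.
\]
\end{thm}

\begin{proof}
\step{1}{A power saving.}
Let $\pi$ be irreducible of conductor $q$. Let $E_\alpha$ be the projection onto the eigenvalues of $\pi(\exp X_\alpha)$ of order at most $K$. Induce $\pi$ to $G(\QQ)$, apply Lemma \ref{lem-weyl} to $\tilde h$, and let the lengths tend to infinity. This gives $\norm{\EE\,\pi(\tilde h)(1-E_\alpha)}\lesssim K^{-c}$. The product $E_1\cdots E_m$ is the image under $\pi$ of a sum of functions with periods at most $K^m$. So it vanishes if $K^m<q$, and the first bound follows.

By the Chinese remainder theorem, $S$ is multiplicative. For the second bound it is therefore enough to show that
\begin{equation}\label{local}
S(p^j)^2\lesssim_\epsilon p^{-1+\epsilon}
\end{equation}
for large primes $p$, uniformly in $j\ge1$. Indeed, the Euler product of $\sum_qS(q)^2q^{-2\epsilon}$ then converges.

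\step{2}{Prime conductor.}
Let $\FF=\FF_{p^v}$. Consider the operator $Af(y,x)=\EE_{n\in\FF}f(h(n,y)^{-1}x)$ on functions of mean zero on $G(\FF)$. We use counting measure in $x$ and normalized counting measure in $y\in\FF^r$. We claim that
\begin{equation}\label{field-saving}
\norm A\lesssim|\FF|^{-c}.
\end{equation}
Take a non-trivial irreducible representation $\pi$ of $G(\FF)$, and factor out the layers above the highest layer on which it is non-trivial. That layer now acts by a non-trivial character. Apply Lemma \ref{lem-diff} to $\tilde h$ in the quotient. For large $p$, one of the $\Lambda$ gives a non-trivial additive character $\psi(t)=\pi(\exp t\Lambda)$ of $\FF$. After $d$ applications of Cauchy--Schwarz,
\[
\norm{\EE\,\pi(\tilde h)}^{2^{d+1}L}\le\EE_{t\in\FF^d}\psi(t_1\cdots t_d)\le d/|\FF|,
\]
which proves \eqref{field-saving}.

Let $f_0=1_{\{1\}}-|\FF|^{-m}$, and obtain $f_1,f_2,\ldots$ by applying $A$ and $A^*$ alternately. Put
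\[
c_l(v)=\norm{f_l}^2=|\FF|^{-m}\operatorname{tr}(A^*A)^l,\qquad\varrho_l=\limsup_{v\to\infty}c_l(v)^{1/v}.
\]
Up to an integer power of $|\FF|$, the function $f_l$ is the size of the fibres of a polynomial map minus a power of $|\FF|$. By Lemma \ref{lem-weights}, $\varrho_l\in p^\ZZ\cup\{0\}$. Also $\varrho_0=1$, and \eqref{field-saving} gives $\varrho_{l+1}\le p^{-2c}\varrho_l$. Consequently $\varrho_l\le p^{-l}$.

On the other hand, $c_l(v)+|\FF|^{-m}$ is the probability that a product of $l$ independent values of $\tilde h$ equals $1$. By fact \ref{fact-zeta} of Appendix \ref{appendix}, $c_l(v)$ is a sum of $O_l(1)$ terms $\pm z^v$, uniformly in $p$. After cancellation, the largest $|z|$ equals $\varrho_l$. So $c_l(1)\lesssim_lp^{-l}$, and hence $S(p)^{2l}\lesssim_lp^{m-l}$. Taking $l$ large gives \eqref{local} for $j=1$.

\step{3}{Higher prime powers.}
Let $\pi$ have conductor $p^j$ with $j\ge2$. The normal subgroup $\Gamma(p^{j-1})/\Gamma(p^j)$ is the additive group $\mfg(\FF_p)$. So $\pi$ splits into eigenspaces indexed by non-zero $\xi\in\mfg(\FF_p)^*$, and the group permutes them by the coadjoint action. Let $\vartheta=h^{-1}\frac{\partial h}{\partial n}$. Averaging over the shifts of $n$ by multiples of $p^{j-1}$ gives
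\[
\pi(h^y)=\EE_n\,\pi(h(n,y))\,1_{\{\xi(\vartheta(n,y))=0\}}.
\]
Hence the $(\xi',\xi)$ block of $\EE_y\pi(h^y)^*\pi(h^y)$ has norm at most
\[
k(\xi,\xi')=\mathbb P\bigl(\xi(\vartheta(n,y))=\xi'(\vartheta(n',y))=0,\ \tilde h(n,n',y)\xi=\xi'\bigr).
\]
This kernel is symmetric. By Schur's test, the squared norm of $(\pi(h^y))_y$ on the eigenspaces in a set $\Sigma$ is at most $\max_{\xi\in\Sigma}\sum_{\xi'\in\Sigma}k(\xi,\xi')$.

Over $\QQ$, let $\mathfrak d_0\subset\mfg^*$ be the annihilator of all values of $\vartheta$. Let $\mathfrak d_{l+1}$ consist of those $\xi\in\mathfrak d_l$ with $\tilde h\xi\in\mathfrak d_l$ identically. These subspaces decrease to a $G$-invariant one. Its annihilator is an ideal containing the values of $\vartheta$, so $h$ is trivial modulo this ideal. Since $h$ is generating, the chain ends at $0$.

For large $p$ the chain reduces correctly modulo $p$. Take for $\Sigma$ the complement of $\mathfrak d_0$, or one of the sets $\mathfrak d_l\setminus\mathfrak d_{l+1}$. In each case the row sum is at most the probability that a non-zero polynomial of bounded degree vanishes, which is $O(1/p)$. There are at most $m+1$ such sets, and \eqref{local} follows.
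\end{proof}

\section{Minor arc analysis}\label{sec-minor}

\subsection{One scale}

\begin{prop}\label{prop-single}
The following bounds hold in every unitary representation, when all scales and the logarithms of all lengths are at least $C\log(QK)$.
\begin{enumerate}[label=(\alph*)]
\item Let $\sm$ be as in Lemma \ref{lem-weyl}, for a grading of $G$ in which each $X_\alpha$ has a weight $w$ with $N^w=b^{\lambda_\alpha}$. Then $\norm{\sm(1-P_{K,\lambda})}\lesssim K^{-c}$.
\item Let $\kappa$ have complexity $Q$, let $T^\omega=\tau_\omega(\kappa_\lambda)$, and let $\omega$ be uniform on $|\omega_l|\le R_l$. Then
\[
\norm{T(1-P_{K,\lambda^+})}+\norm{(1-P_{K,\lambda^+})T}\lesssim Q^CK^{-c}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $K_1$ be a small power of $K$, and let $P^0=(\Pi^0_{K_1})_\lambda$. Telescope $1-P^0$ over its $m$ factors. Lemma \ref{lem-weyl} and \eqref{multiplier} give $\norm{\sm(1-P^0)}\lesssim K_1^{-c}$. Moreover $\norm{P^0(1-P_{K,\lambda})}\lesssim K_1^C/K$ and $\norm{P_{K,\lambda}}\lesssim1$. This proves (a).

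For (b) we may assume that $K\ge Q^C$ and that $\kappa$ has one period $q\le Q$. Let $\sigma$ be the law of $\prod_{\alpha\le\nu}\exp(n_\alpha X_\alpha)$, with $n_\alpha$ uniform on the multiples of $q$ in $[0,b^{\lambda_\alpha}/K_1]$. Then $\norm{\kappa_\lambda(1-\sigma)}_1\lesssim Q^C/K_1$. The kernel $\EE_\omega\tau_\omega(\sigma^*\sigma)$ is the law of a homogeneous generating map into $G^+$. Up to a factor $(QK_1)^C$, part (a) applies to it. This gives the first bound.

For the second, use the first to replace $T$ by $TP_{K_1,\lambda^+}$. By Lemma \ref{lem-riemann}(a), this is essentially the kernel of a symbol of complexity $(QK_1)^C$. Multiplication by $P_{K,\lambda^+}$ changes it by $O((QK_1)^C/K)$.
\end{proof}

Now let $G(\QQ)$ act on $L^2(G(\RR))$ through the first component of $\iota_\lambda$, and similarly for $G^+$. Let all scales tend to infinity. The kernels converge strongly to their real parts, and we obtain
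\begin{equation}\label{real-gain}
\norm{(\Phi_{2K}-\Phi_K)*\tau_t\phi}+\norm{\tau_t\phi*(\Phi_{2K}-\Phi_K)}+\norm{\sigma_I*(\Phi_{2K}-\Phi_K)}\lesssim Q^CK^{-c}.
\end{equation}
Here $\phi$ has complexity $Q$, and $t$ is uniform in an interval $I\subset[0,1]$ with $|I|\ge1/Q$. The measure $\sigma_I$ is the law of $h(t)$, for a curve family $h$ without parameters.

\subsection{All scales in a moving direction}
For a single $\omega$, the average in the direction $V(\omega)$ may have a large minor arc part at infinitely many scales. The next proposition shows that this is rare in $\omega$.

\begin{prop}\label{prop-key}
Write a polynomial $V(\omega)\in\mfn$ of bounded degree as $\rho^+\tau_\omega X_1$, with $G$ the line. Let $\chi$ have complexity $Q\le K$, and let $\omega$ be uniform in a box with all sides $R_i\ge K^C$. For $l\ge K^3$ put $\chi_l=\chi[V(\omega),b^l]$ and $P_l=\rho^+(P_{K,l^+})$.
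\begin{enumerate}[label=(\alph*)]
\item We have $\EE_\omega\norm{\sup_l|\chi_l(1-P_l)f|}^2\lesssim Q^CK^{-c}\norm f^2$.
\item If $\int\chi=0$, there are functions $f_l$, independent of $\omega$, such that
\[
\sum_l\norm{f_l}^2\lesssim(\log K)^3\norm f^2,\qquad\EE_\omega\sum_l\norm{\chi_l(f-f_l)}^2\lesssim Q^CK^{-c}\norm f^2.
\]
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $K$ is large, and we suppress $\rho^+$. Let $W=K!$ and $l_0=K^2$, and let $K_1$ be a small power of $K$. For $j\ge l_0$ put
\[
Y_j=\prod_\alpha\zeta_K[WX_\alpha,b^{j^+_\alpha}/W],\qquad\Delta_j=Y_j-Y_{j+1},\qquad U_j=\zeta_{K_1}[V(\omega),b^j],
\]
where the product is over the basis of $G^+$. Put also
\[
Z_j=U_j\Delta_j,\qquad Z_*=U_{l_0}(1-Y_{l_0}).
\]
Thus $Y_j$ is a probability measure on $\Gamma(W)$. Apply Proposition \ref{prop-single}(b) at a level $K_2$ which is a small power of $K$ and a large power of $K_1$. Since $P_{K_2,j^+}$ is almost invariant under $Y_j$ and $Y_{j+1}$, we get $\norm{Z_j},\norm{Z_*}\lesssim K^{-c}$.

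We also need almost orthogonality. Let $\sigma$ have sum zero on every coset of $\Gamma(W)$, and let it be supported in a box of size $K^C$ at scale $j^+$. Let $\gamma$ lie in such a box at scale $l^+$, with $l\ge j$. If $x,x'$ lie in the support of $\sigma$ and in the same coset, then $\gamma^{-1}x^{-1}x'\gamma$ belongs to $\Gamma(W)$ and has size $K^Cb^{j-l}$ at scale $l^+$. As $Y_l$ is Lipschitz on $\Gamma(W)$, this gives
\begin{equation}\label{orth}
\norm{\sigma\gamma Y_l}_1+\norm{Y_l\gamma\sigma}_1\lesssim K^Cb^{j-l}\norm\sigma_1,
\end{equation}
and the same holds with $Y_l^*$. By the Cotlar--Stein lemma, $Z=\sum_jZ_j$ has norm $O(K^{-c})$.

Call a sequence $(T_l)$ \emph{harmless} if $\EE_\omega\sum_l\norm{T_lf}^2\lesssim Q^CK^{-c}\norm f^2$. We claim that $T_l=\sum_jB_{l,j}\Delta_j$ is harmless whenever
\begin{equation}\label{harmless}
\norm{B_{l,j}}\le K^C\qquad\text{and}\qquad\norm{B_{l,j}\Delta_j}\le Q^C\min(K^{-c},K^Cb^{-|l-j|}).
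\end{equation}
To see this, fix $l-j$, let $\eta$ be the right-hand side of the second bound, and put $T'_j=B_{l,j}\Delta_j$. By \eqref{orth}, $\|T'_j(T'_{j'})^*\|\le\min(\eta^2,K^Cb^{-|j-j'|})$. Schur's test bounds the square function of $(T'_j)$ by $O(\eta\log(2+K/\eta))$. Summing over $l-j$ proves the claim.

For $j\le l$ we have $\norm{\chi_l(1-U_j)}_1\lesssim Q^Cb^{j-l}/K_1$. Telescoping $1-Y_l$, we find that
\begin{equation}\label{cone}
\chi_l(1-Y_l)=\chi_l\Bigl(Z_*+\sum_{j<l}Z_j\Bigr)+\text{harmless}.
\end{equation}

For (a), write
\[
\sum_{j<l}Z_j=(1-Y_l)Z+\sum_{j<l}Y_lZ_j-\sum_{j\ge l}(1-Y_l)Z_j.
\]
The last two sums satisfy \eqref{harmless}, by \eqref{orth}. The maximal operators of $(\chi_l)$ and $(Y_l)$ have norms $O(Q^C)$ and $O(1)$, and they are applied to the small functions $Z_*f$ and $Zf$. So (a) holds with $Y_l$ in place of $P_l$. Finally,
\[
1-P_l=(1-P_{l_0})+(1-Y_l)P_{l_0}+(Y_lP_{l_0}-P_l).
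\]
For the first term, replace $\chi_l$ by $\chi_lU_{l_0}$ at a harmless cost and use Proposition \ref{prop-single}(b). The second term has just been treated, as $\norm{P_{l_0}}\lesssim1$. The third is $K^{-1}$-negligible by Lemma \ref{lem-riemann}(d) with $E=\emptyset$.

For (b), multiply $\chi_l$ by $\EE_{0\le t<W}\exp(tV(\omega))$. This changes it by $Q^CWb^{-l}$ in $\ell^1$, which is harmless. Now $\chi_l$ has sum zero on the cosets of $\Gamma(W)$, so \eqref{orth} applies to it. Put $f_l=(Y_l-Y_{l+L})f$ with $L=\lceil C\log K\rceil$. The first bound in (b) follows from \eqref{orth} and Schur's test.

The sequence $\chi_lY_{l+L}=\sum_{j\ge l+L}\chi_l\Delta_j$ satisfies \eqref{harmless}. So does $\sum_{j\ge l}\chi_lZ_j$. By \eqref{cone}, only $\chi_l(Z_*+Z)$ remains, and it is harmless by \eqref{lp-one}.
\end{proof}

\section{A Littlewood--Paley decomposition}\label{sec-lp}

The next lemma splits a function of several scales into pieces which, in each scale, either have cancellation or are plain averages. The pieces keep the operator norm of the original function. Let $\Psi_E=\prod\zeta(x_\alpha)$, a probability density on $H_E(\RR)$.

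\begin{lem}\label{lem-expand}
Fix $A\ge1$ and $E_0\subset[\nu]$. Every $\phi$ of complexity $Q$ is a sum of $O(1)$ functions, each of one of two kinds. A function of the first kind is bounded by $Q^{-A}$ times the normalized indicator of a centred box containing $[-1,1]^m$. A function of the second kind has the form
\[
\psi=\theta*D_r(X_{\alpha_r})*\cdots*D_1(X_{\alpha_1}),\qquad r\ge0,
\]
with the following properties.
\begin{enumerate}
\item There are sets $E_0\subset E_1\subset\cdots\subset E_r=E$, each with one more element than the last, such that the weight of $X_{\alpha_l}$ is supported in $E_l$ but not in $E_{l-1}$.
\item The $D_l$ have complexity $Q^C$, satisfy $\int D_l=0$ and $\norm{D_l}_1\le2$, and do not depend on $\phi$.
\item The function $\theta$ has complexity $Q^C$ and equals $\Psi_E*\bar\theta$, with $\bar\theta$ carried by $G_E$. It depends linearly on $\phi$. Moreover $\norm\theta_1\lesssim\norm\phi_1$, and $\norm\theta\lesssim\norm\phi$ for the operator norms, also for families.
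\end{enumerate}
\end{lem}

\begin{proof}
We describe one step of a recursion, with current set $E$ and with $Q$ bounding the complexity of everything constructed so far. Let $\bar\phi$ be the push-forward of $\phi$ to $G_E$. Then $\theta=\Psi_E*\bar\phi$ gives a term of the second kind. The difference $\phi_0=\phi-\theta$ has integral zero on every coset of $H_E$, and it vanishes if $E=[\nu]$.

The basis vectors whose weight has exactly one non-zero entry outside $E$ generate the Lie algebra of $H_E$. So some product of the corresponding one-parameter groups is a submersion onto $H_E$ at some point. Choose smooth probability densities $\chi_v$ near that point. Then $\Omega=\chi_1(X_{\beta_1})*\cdots*\chi_L(X_{\beta_L})$ has a smooth, compactly supported density on $H_E$.

Dilate all these measures by the scale $(l,\ldots,l)$, where $b^l$ is a large power of $Q$, and keep their names. By the cancellation of $\phi_0$ and the mean value theorem, $|\phi_0*\Omega|$ is at most $Q^Cb^{-l}$ times the normalized indicator of a box. So it is of the first kind, and it remains so after convolution with the earlier $D$'s, which live on $G_E$. Next,
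\[
\phi_0-\phi_0*\Omega=\sum_v\phi_v*\bigl(1-\chi_v(X_{\beta_v})\bigr),\qquad\phi_v=\phi_0*\chi_1(X_{\beta_1})*\cdots*\chi_{v-1}(X_{\beta_{v-1}}).
\]
Each $\phi_v$ has complexity $Q^C$, and both of its norms are at most twice those of $\phi$. We replace the unit mass $1$ by $\zeta_K(X_{\beta_v})$, with $K$ a large power of $Q$. The error is of the first kind. Put $D=\zeta_K-\chi_v$, add to $E$ the new index in the weight of $X_{\beta_v}$, and apply the step to $\phi_v$. The recursion stops after at most $\nu+1$ rounds.
\end{proof}

Let $\phi\otimes a$ be a symbol of complexity $Q$ whose periods divide $W$. Suppose that $l_0$, and $\lambda_\alpha-l_0$ for $\alpha\in[\nu]\setminus E_0$, are all at least $\log W+C\log Q$. For a term $\psi$, obtain $\lambda^\flat$ from $\lambda$ by replacing the entries outside $E$ with $l_0$. Lemma \ref{lem-riemann}(d) and \eqref{negligible} give
\begin{equation}\label{majorant}
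|\rho((\phi\otimes a)_\lambda)f|\lesssim Q^{-3}\cM f+\sum_\psi\cM_\psi\bigl(\rho((\psi\otimes a)_{\lambda^\flat})f\bigr).
\end{equation}
Here $\cM$ and $\cM_\psi$ are products of at most $m$ operators $M_{\rho X_\alpha,j}$ or $M_{W\rho X_\alpha,j}$, and we may take any $j\le\min(\ul,l_0)$.

By Lemma \ref{lem-riemann}(b), up to a $Q^CWb^{-l_0}$-negligible kernel,
\begin{equation}\label{factor}
(\psi\otimes a)_{\lambda^\flat}\approx(\theta\otimes a)_{\lambda^\flat}\cD_\lambda,\qquad\cD_\lambda=D_r[WX_{\alpha_r},b^{\lambda_{\alpha_r}}/W]\cdots D_1[WX_{\alpha_1},b^{\lambda_{\alpha_1}}/W].
\end{equation}
Fix the entries of $\lambda$ in $E_0$, and let $\sum_\lambda$ run over the entries in $E\setminus E_0$. The $l$-th factor of $\cD_\lambda$ brings in exactly one new entry. Applying \eqref{lp-one} $r$ times therefore gives
\begin{equation}\label{lp-many}
\sum_\lambda\norm{\rho(\cD_\lambda)f}^2\lesssim(\log Q)^\nu\norm f^2.
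\end{equation}

\begin{lem}\label{lem-key}
In this setting take $W=Q!$. Let $\omega$ be one variable, uniform on $|\omega|\le R$, and let $u=(\omega/R,\omega)$. Suppose that $K\ge Q^C$, that $R\ge K^C$, that the fixed entries of $\lambda$ are at least $\log R$, and that $l_0\ge\log R+K^3$. Then, with $\kappa=\psi\otimes a$,
\[
\EE_\omega\Bigl\|\sup_\lambda\bigl|\rho^+\bigl(\tau_\omega(\kappa_{\lambda^\flat})-(\Pi_K*\tau_u\kappa)_{\lambda^{\flat+}}\bigr)f\bigr|\Bigr\|^2\lesssim Q^CK^{-c}\norm f^2.
\]
\end{lem}

\begin{proof}
We suppress $\rho^+$. We first find functions $f_\lambda$, independent of $\omega$, such that
\begin{equation}\label{localize}
\sum_\lambda\norm{f_\lambda}^2\lesssim(\log K)^C\norm f^2,\qquad\EE_\omega\sum_\lambda\norm{\tau_\omega(\cD_\lambda)(f-f_\lambda)}^2\lesssim Q^CK^{-c}\norm f^2.
\end{equation}
We add the factors of $\cD_\lambda$ one at a time, from the right. Suppose that \eqref{localize} holds for the product $\cD'$ of the first $l-1$ factors, with functions $f_{\lambda'}$. By \eqref{lp-one}, we may replace $f$ by $f_{\lambda'}$ also after the $l$-th factor is applied.

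Now fix $\lambda'$. Then $\tau_\omega(\cD')$ is an average of group elements $x(\omega,t)$, where $x$ is polynomial, $t$ runs over a box with sides at least $K^C$, and the weights are at most $Q^C$. Moreover
\[
D_l[V,T]\,x=x\,D_l[\operatorname{Ad}(x^{-1})V,T],
\]
and $\operatorname{Ad}(x^{-1})\tau_\omega(WX_{\alpha_l})$ is a polynomial in $(\omega,t)$ of bounded degree. Apply Cauchy--Schwarz in $t$, and then Proposition \ref{prop-key}(b) to $f_{\lambda'}$ with the variables $(\omega,t)$. The lengths can be made powers of $b$ by a bounded dilation of $D_l$. Summing over $\lambda'$ gives \eqref{localize} for $l$ factors.

Let $T_\lambda=\tau_\omega((\theta\otimes a)_{\lambda^\flat}\cD_\lambda)$ and $P=P_{K,\lambda^{\flat+}}$. Write
\[
(1-P)T_\lambda f=(1-P)T_\lambda(f-f_\lambda)+(1-P)T_\lambda f_\lambda.
\]
We bound the supremum over $\lambda$ by the square sum. The first term is controlled by \eqref{localize}, since $\norm P\lesssim1$. The second is controlled by Proposition \ref{prop-single}(b), \eqref{factor} and the first bound in \eqref{localize}. Finally, \eqref{factor} and Lemma \ref{lem-riemann}(a) let us replace $T_\lambda$ and $PT_\lambda$ by the two kernels in the statement. The errors are $K^{-1}$-negligible for $\rho^+\tau_\omega$ or for $\rho^+$, so \eqref{negligible} applies.
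\end{proof}

\section{Proof of Theorem \ref{thm-max}}\label{sec-max}

We prove a stronger statement, in which the averages run over shifted boxes and are followed by maximal functions in polynomial directions.

Let $k\ge0$, and consider integers $j_1\ge\cdots\ge j_k\ge j_{k+1}=0$. A \emph{cell} of complexity $Q$ is a product $I=\prod I_l\subset[0,1]^k$ of intervals with $|I_l|\ge1/Q$. We put $I(j)=\prod b^{j_l}I_l$.

\begin{defi}
A \emph{factor of level} $i\in[k+1]$ is an operator $M_{V(n),j_i}$, where $V$ is a polynomial in $n_i,\ldots,n_k$ only. Given factors $M^{(1)},\ldots,M^{(r)}$ and a polynomial map $g$, the \emph{outer operator} acts on families $F=(F_{j,n})$ of non-negative functions by
\[
\cO_IF=\sup_j\frac1{|I(j)|}\sum_{n\in I(j)}g(n)M^{(1)}\cdots M^{(r)}F_{j,n}.
\]
The supremum is over those $j$ for which all sides of $I(j)$ are at least $1$. The \emph{type} of $\cO$ is the list of the levels. A type is \emph{good} if, for all $\epsilon>0$ and $d$, we have $\norm{\cO_If}\lesssim_{\epsilon,d}Q^\epsilon\norm f$ for constant families $f$. The bound must be uniform over systems, cells of complexity $Q$, and polynomials of degree at most $d$.
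\end{defi}

\begin{defi}
Fix a group $G$ and a curve family $h$ with $i-1$ parameters. Let $u=(t,y)$ be uniform in $(I_1\times\cdots\times I_{i-1})\times\Zh^{i-1}$. A family $\kappa^u=\phi^t\otimes a^y$ is \emph{admissible} of complexity $Q$ if the following hold.
\begin{enumerate}
\item We have $\norm{\phi^t}_1\lesssim1$, and $\partial_t^\beta\phi^t$ has complexity $Q$ for all $\beta\in\{0,1\}^{i-1}$.
\item We have $a^y=a^y*\se_{\le Q}$, and $a^y*\se_q$ depends only on $y$ modulo $q$.
\item We have $a^y=\tilde a^y*h^y$, where each $\tilde a^y$ has operator norm at most $1$.
\end{enumerate}
It is \emph{$\delta$-small} if $\norm\phi\lesssim Q^{-\delta}$, or if $a^y*\se_q=0$ for all $y$ and all $q\le Q^\delta$.
\end{defi}

An admissible family consists of symbols of complexity $Q^C$. Let $\rho_n$ depend polynomially on $n_i,\ldots,n_k$, and let $u(n)=(n_l/b^{j_l},n_l)_{l<i}$. For $\delta>0$ define
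\[
\cT_{j,n}f=1_{\{j_{i-1}\ge Q^\delta\}}\sup\bigl\{|\rho_n(\kappa^{u(n)}_\lambda)f|:\ul\ge\max(j_i,Q^\delta)\bigr\}.
\]
The indicator is omitted when $i=1$.

\begin{prop}\label{prop-main}
For every $k$, all types are good. Moreover, the following hold for each good type and each $i\in[k+1]$.
\begin{enumerate}
\item[$(A_i)$] The type obtained by appending a factor of level $i$ on the right is good.
\item[$(B_i)$] Let $\delta,\epsilon>0$, and let $I$ and the admissible family $\kappa$ have complexity $Q$. Then $\norm{\cO_I\cT f}\lesssim_{\delta,\epsilon}Q^\epsilon\norm f$. If $\kappa$ is $\delta$-small, then $\norm{\cO_I\cT f}\lesssim_\delta Q^{-c}\norm f$ for some $c=c(\delta)>0$.
\end{enumerate}
\end{prop}

The case $p=2$ of Theorem \ref{thm-max} follows from the goodness of the empty type. Indeed, take $b=2$ and $I=[0,1]^k$, enlarge each side of the rectangle to a power of $2$, and consider the $k!$ orderings of the sides. Interpolation with $L^\infty$ gives the other $p$.

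\begin{proof}[Proof of Proposition \ref{prop-main}]
We use induction on $k$, and assume the proposition for fewer variables. We prove $(A_{k+1})$, $(B_{k+1})$, $(A_k)$, $(B_k)$, \ldots, $(A_1)$, $(B_1)$ in this order. Then we show that the empty type is good, which by the $(A_i)$ makes all types good.

We may assume that $Q$ is large. In $(A_i)$ we can enlarge it, and for bounded $Q$ the statement $(B_i)$ follows from \eqref{negligible} and $(A_i)$. The statement $(A_{k+1})$ is the maximal ergodic theorem, because the direction is constant.

\step{1}{Freezing the short variables.}
Let $i\le k$. Replace the supremum over $j_i,\ldots,j_k$ by a sum, and take the averages in $n_i,\ldots,n_k$ outside. This gives
\begin{equation}\label{freeze}
\norm{\cO_IF}\lesssim\sum_{j_i\ge\cdots\ge j_k}\EE_{n_i,\ldots,n_k}\norm{\cO'F},
\end{equation}
where $\cO'$ is an outer operator in $n_1,\ldots,n_{i-1}$. The inductive hypothesis applies to $\cO'$, uniformly in the frozen values. We use this in two ways.

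First, the range $j_i\le Q^{\delta'}$ has $O(Q^{k\delta'})$ terms. So, for small enough $\delta'>0$, its contribution to $(A_i)$ or $(B_i)$ is acceptable. In the case of $(B_i)$ we apply the same statement in $i-1$ variables, where $i$ is the top level.

Second, let $K_0\ge Q$ and $J=\max(K_0,j_i)$. Call $F$ an \emph{error} if it does not depend on $n_l$ or $j_l$ for $l<i$, and
\begin{equation}\label{error}
\EE_{|n_i|\le b^{j_i}}\norm{F_{j,n}}\lesssim J^{-k-3}\norm f
\end{equation}
uniformly in the other variables. Passing from $|n_i|\le b^{j_i}$ to the cell costs a factor $O(Q)$. Hence \eqref{freeze} gives $\norm{\cO_IF}\lesssim K_0^{-1}\norm f$ for every error.

\step{2}{Proof of $(B_{k+1})$.}
Here $\rho$ is constant, and all the $j_l$ with $l\le k$ and all the scales are at least $Q^\delta$. List the $q\le Q$ for which $a^y*\se_q$ is not identically zero, in order of decreasing $S(q)$. Cut the list into consecutive blocks $\cB$ of $\lceil Q^{\delta/2}\rceil$ terms. Put
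\[
\se_\cB=\sum_{q\in\cB}\se_q,\qquad S_\cB=\max_{q\in\cB}S(q),\qquad W_\cB=\prod_{q\in\cB}q.
\]
For every block but the first, $S_\cB^2$ is at most the mean of $S(q)^2$ over the preceding block. By Theorem \ref{thm-sqrt},
\begin{equation}\label{blocks}
\sum_\cB S_\cB^2\le\max S(q)^2+Q^{-\delta/2}\sum_{q\le Q}S(q)^2\lesssim\max S(q)^2+Q^{-\delta/4},
\end{equation}
where the maximum is over the list. This is always $O(1)$, and it is $O(Q^{-c})$ if the list contains no $q\le Q^\delta$.

Let $F_\cB^u=\sup_\lambda|\rho((\phi^t\otimes(a^y*\se_\cB))_\lambda)f|$. This function depends on $y$ only modulo $W_\cB$. Moving $t$ by $Q^{-C}$ changes it by at most $Q^{-3}\cM f$. Split $I$ into equal cells of diameter at most $Q^{-C}$, and split $n$ into residue classes modulo $W_\cB$.

In a residue class, substitute $n=r+W_\cB n'$. Note that $\log W_\cB\lesssim Q^{\delta/2}\log Q$, which is much smaller than $j_k$. So, after a bounded enlargement, $n'$ runs over a cell of complexity $Q^C$ at the scales $j_l-\lfloor\log W_\cB\rfloor$. The polynomials keep their degrees. Each piece is therefore dominated by an outer operator of the same good type, applied to a constant family. Averaging over the pieces gives
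\begin{equation}\label{pieces}
\norm{\cO_I\cT f}\lesssim Q^\epsilon\Bigl(\sum_\cB\EE_u\norm{F^u_\cB}+Q^{-1}\norm f\Bigr).
\end{equation}

Let $l_0=\lfloor Q^\delta/2\rfloor$ and $f_\cB=\rho((\Phi_1\otimes\se_\cB)_{(l_0,\ldots,l_0)})f$. The $\se_\cB$ are orthogonal projections, so Lemma \ref{lem-norm} gives $\sum_\cB\norm{f_\cB}^2\lesssim\norm f^2$. By Lemma \ref{lem-riemann}(c), we may replace $f$ by $f_\cB$ in $F^u_\cB$.

Apply \eqref{majorant} and \eqref{factor} with $E_0=\emptyset$ and $W=W_\cB$, and bound the supremum over $\lambda^\flat$ by the square sum. The family $\theta^t\otimes(a^y*\se_\cB)$ has norm $O(\norm\phi S_\cB)$. So Lemma \ref{lem-norm} and \eqref{lp-many} give
\[
\EE_u\norm{F_\cB^u}\lesssim(\log Q)^\nu\bigl(\norm\phi S_\cB\norm{f_\cB}+Q^{-3}\norm f\bigr).
\]
Insert this in \eqref{pieces}, and apply Cauchy--Schwarz and \eqref{blocks}. Since $\norm\phi\lesssim1$, this proves both parts of $(B_{k+1})$.

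\step{3}{Turning a variable into a parameter.}
From now on $i\le k$, and $(B_{i+1})$ is known. Write $\rho_n=\rho^+_n\tau_{n_i}$, where $\rho_n^+$ depends only on $n_{i+1},\ldots,n_k$, and take $R=b^{j_i}$. Given an admissible $\kappa$ of complexity $Q$, and $K\ge Q$, define
\[
\kappa_K^+=\Pi_K*\tau_{u_i}\kappa^u.
\]
Everything in this step also holds with the convolution in the opposite order. The family $\kappa^+_K$ has $i$ parameters. It is admissible of complexity $K^C$ for the curve family $\tau_{y_i}h(n,y)$, because $\se_{\le K}$ is central. If $\kappa$ is $\delta$-small and $K\le Q^C$, then $\kappa_K^+$ is $c\delta$-small. Indeed, pushing forward neither increases norms nor creates smaller conductors.

The difference $\kappa^+_{2K}-\kappa^+_K$ equals
\[
\bigl((\Phi_{2K}-\Phi_K)*\tau\phi\bigr)\otimes(\se_{\le2K}*\tau a)+(\Phi_K*\tau\phi)\otimes\bigl((\se_{\le2K}-\se_{\le K})*\tau a\bigr).
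\]
Let $C_0$ be large and $K\ge Q^{C_0}$. By \eqref{real-gain}, both terms are $c$-small admissible families of complexity $K^C$.

Fix $A'$ and $K_0\ge Q^{C_0}$. Apply $(B_{i+1})$ to these terms, and sum over $K\in\{K_0,2K_0,4K_0,\ldots\}$. For every good type we obtain
\begin{equation}\label{telescope}
\Bigl\|\cO_I\Bigl(\sup_{K\le j_i^{A'}}\ \sup_{\ul\ge j_i}\bigl|\rho_n^+\bigl((\kappa^+_K-\kappa^+_{K_0})_{\lambda^+}\bigr)f\bigr|\Bigr)\Bigr\|\lesssim K_0^{-c}\norm f,
\end{equation}
with $c=c(A')>0$. The restriction $K\le j_i^{A'}$ supplies the lower bounds on $j_i$ and on the scales which $(B_{i+1})$ requires.

\step{4}{Proof of $(A_i)$.}
Let $\chi$ be a fixed test function. Let $\kappa=\chi\otimes1$ on the line, with $h(n)=\exp(nX_1)$ and $\rho_nX_1=V(n)$, and use the opposite order in $\kappa_K^+$. We claim that, for $\delta'>0$ and $K_0\ge Q^{C_0}$,
\begin{equation}\label{approx-line}
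\Bigl\|\cO_I\Bigl(1_{\{j_i\ge K_0^{\delta'}\}}\sup_{l\ge j_i}\bigl|\chi[V(n),b^l]f-\rho_n^+\bigl((\kappa^+_{K_0})_{l^+}\bigr)f\bigr|\Bigr)\Bigr\|\lesssim K_0^{-c}\norm f.
\end{equation}
For each $j_i$, choose levels $K\asymp J^A$ and $K'\asymp J^{A^2}$ as in Step 3, with $A$ large. They are at most $j_i^{A'}$ for a suitable $A'$, so $R$ exceeds any fixed power of them.

For $l\ge K^3$, replace $\chi[V(n),b^l]$ by the kernel of $\kappa_K^+$, using Proposition \ref{prop-key}(a) and Lemma \ref{lem-riemann}(a). For each $l$ with $j_i\le l<K^3$, replace it by the kernel of $\kappa^+_{K'}$, using Proposition \ref{prop-single}(b). In \eqref{error} these replacements cost $Q^C(K^{-c}+K^3(K')^{-c})$, so they are errors when $A$ is large. Now \eqref{telescope} gives \eqref{approx-line}.

For $f\ge0$ and a suitable $\chi$, we have $M_{V,j_i}f\lesssim\sup_{l\ge j_i}\chi[V,b^l]f$. Take $K_0=Q^{C_0}$. The range $j_i<K_0^{\delta'}$ is covered by Step 1. In the remaining range use \eqref{approx-line}, and apply $(B_{i+1})$ to $\kappa^+_{K_0}$. This proves $(A_i)$.

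\step{5}{Proof of $(B_i)$.}
Let $K_0$ be a large power of $Q$. By Step 1 we may assume that $j_i\ge K_0^{\delta'}$. Put $J_0=J$ and $J_{v+1}=J_v^A$, with $A$ large. For every $\lambda$ with $\ul\ge j_i$ there is $v\le\nu$ such that no $\lambda_\alpha-j_i$ with $\alpha\le\nu$ lies in $(J_v,J_{v+1}]$. Let
\[
E_0=\{\alpha\le\nu:\lambda_\alpha-j_i\le J_v\},\qquad l_0=j_i+\lfloor J_{v+1}/2\rfloor,
\]
and choose a level $K\asymp J_{v+1}^{1/4}$.

Apply \eqref{majorant} with $W=Q!$ and $j=j_i$. The operators $\cM$ and $\cM_\psi$ are products of factors of level $i$. By $(A_i)$, appending them gives good types. In particular, the first term of \eqref{majorant} contributes $O(Q^{-1}\norm f)$. The families $\psi^t\otimes a^y$ depend on $E_0$, but not on $j_i$ or $v$, so there are $O(1)$ of them. They are admissible of complexity $Q^C$, and they are $c\delta$-small if $\kappa$ is $\delta$-small.

For each of these families, we replace $\rho_n((\psi^t\otimes a^y)_{\lambda^\flat})$ by $\rho_n^+$ of the kernel of $(\psi\otimes a)^+_K$. We check that the supremum of the difference over $\lambda$ and $u$ is an error.
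\begin{enumerate}
\item The entries of $\lambda$ in $E_0$ take $O(J_v^\nu)$ values, and we sum over them.
\item We have $a^y=\sum_{q\le Q}a^y*\se_q$. Each summand takes at most $Q^k$ values as $y$ varies, and we sum over these too.
\item The supremum over $t$ is at most $Q^k$ times the sum of the integrals of the derivatives $\partial_t^\beta$, $\beta\in\{0,1\}^{i-1}$. By linearity, $\partial_t^\beta\psi^t$ has the same form as $\psi^t$.
\end{enumerate}
Lemma \ref{lem-key} applies to each of the resulting terms. The total in \eqref{error} is $O(J_v^\nu Q^CK^{-c})$, which is $O(J^{-k-3})$ when $A$ is large.

Since $K\le j_i^{A'}$, \eqref{telescope} lets us lower the level from $K$ to $K_0$. Finally, we apply $(B_{i+1})$ to $(\psi\otimes a)^+_{K_0}$. It gives $O(Q^\epsilon)$ in general, and $O(Q^{-c})$ when $\kappa$ is small. This proves $(B_i)$.

\step{6}{The empty type.}
For $k=0$ there is nothing to prove. Otherwise put $\omega=(n_2,\ldots,n_k)$. By the Baker--Campbell--Hausdorff formula,
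\[
g(n)=g(0,\omega)\,\rho_\omega(h(n_1)),\qquad h(t)=\exp(tX_1+t^2X_2+\cdots+t^\nu X_\nu),
\]
for some bounded $\nu$ and a polynomial family $\rho_\omega$. Let
\[
\sm_{j_1}=\frac1{b^{j_1}|I_1|}\sum_{n_1\in b^{j_1}I_1}h(n_1),\qquad\lambda=(j_1,2j_1,\ldots,\nu j_1).
\]
Let $\kappa_K$ be the symbol $(\sigma_{I_1}*\Phi_K)\otimes(h^\emptyset*\se_{\le K})$, where $h^\emptyset$ is the law of $h$ on $\Zh$. It is admissible without parameters.

A Riemann sum in $n_1$, as in Lemma \ref{lem-riemann}, shows that $\sm_{j_1}P_{K,\lambda}-(\kappa_K)_\lambda$ is $(QK)^Cb^{-j_1}$-negligible. Let $K_0\ge Q^{C_0}$ and $j_1\ge K_0^{\delta'}$, and take $K\asymp J^A$. By Proposition \ref{prop-single}(a), $\sm_{j_1}-(\kappa_K)_\lambda$ has norm $O(J^{-k-3})$, which is summable over all $j$.

As in Step 3, $\kappa_{2K}-\kappa_K$ is a sum of two small admissible symbols, by \eqref{real-gain}. Apply $(B_1)$ in the $k-1$ variables $\omega$. Writing $\EE_\omega$ for the average over the remaining sides of $I(j)$, we obtain
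\begin{equation}\label{approx-curve}
\Bigl\|\sup_{j:\,j_1\ge K_0^{\delta'}}\EE_\omega\,g(0,\omega)\bigl|\rho_\omega\bigl(\sm_{j_1}-(\kappa_{K_0})_\lambda\bigr)f\bigr|\Bigr\|\lesssim K_0^{-c}\norm f.
\end{equation}
Take $K_0=Q^{C_0}$. The same statement $(B_1)$ bounds the contribution of $\kappa_{K_0}$ by $O(Q^\epsilon\norm f)$. The $O(K_0^{k\delta'})$ tuples with $j_1<K_0^{\delta'}$ are bounded trivially. So the empty type is good.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-conv}

Fix a cell $I$, a polynomial map $g$, test functions $\chi_1,\ldots,\chi_r$ and levels $i_1\le\cdots\le i_r\le k+1$. Let $V_v$ be a polynomial in $n_{i_v},\ldots,n_k$. We call
\begin{equation}\label{word}
\frac1{|I(j)|}\sum_{n\in I(j)}g(n)\,\chi_1[V_1(n),b^{l_1}]\cdots\chi_r[V_r(n),b^{l_r}]f
\end{equation}
a \emph{word}.

\begin{prop}\label{prop-words}
For $f\in L^2(X)$, every word converges almost everywhere as all the $j_i$ and $l_v$ tend to infinity, subject to $j_1\ge\cdots\ge j_k$ and $l_v\ge j_{i_v}$.
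\end{prop}

\begin{proof}
We use induction on $k$. For fixed $k$, we use lexicographic induction on the numbers of factors of levels $1,2,\ldots,k+1$. It is enough to approximate the word by linear combinations of earlier words, with a difference whose $\limsup$ has arbitrarily small $L^2$ norm. The factors to the left of a given one are dominated by an outer operator, which is good by Proposition \ref{prop-main}.

\step{1}{The last factor has level $k+1$.}
Its direction is constant. By Birkhoff's theorem and the maximal ergodic theorem, there is $f^*\in L^2$ such that
\[
\Bigl\|\sup_{l\ge L}|\chi_r[V_r,b^l]f-f^*|\Bigr\|\longrightarrow0\qquad\text{as }L\to\infty.
\]
So we may delete the last factor and replace $f$ by $f^*$.

\step{2}{The last factor has level $i\le k$.}
By \eqref{approx-line}, we may replace it by $\rho_n^+((\kappa^+_{K_0})_{l^+})$, with $K_0$ large and fixed. Let $W=K_0!$. The function $\kappa^+_{K_0}$ of $(t_i,y_i)$ and $(x,z)\in\GG$ is continuous and has period $W$ in $y_i$ and $z$. So it is a uniform limit, with fixed compact support, of linear combinations of functions
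\[
1_{I'}(t_i)\,1_{\{y_i\equiv r\}}\,1_{\{z\equiv z^0\}}\prod_\alpha\chi'_\alpha(x_\alpha),
\]
where $I'$ is an interval and the congruences are modulo $W$. The error in this approximation is controlled by \eqref{negligible}. Up to an $o(1)$-negligible kernel, the last two factors have the kernel
\[
W^{-m}\prod_\alpha\exp(z^0_\alpha X_\alpha)\,\chi'_\alpha[WX_\alpha,b^{l^+_\alpha}/W].
\]
After applying $\rho_n^+$ and dilating the $\chi'_\alpha$, this is a product of factors of level $i+1$ and of group elements that are polynomial in $n_{i+1},\ldots,n_k$. Move these elements to the left and absorb them into $g$. This conjugates the directions without changing their levels.

The indicator $1_{I'}(t_i)$ shrinks the cell. To remove the congruence on $n_i$, split all the variables into classes modulo $W$ and substitute $n=r'+Wn'$. Then $n'$ runs over the cell $I/W$ at the same scales, apart from $O(1)$ values at the ends of each side. For large $j$, these values lie in cells with one side of any prescribed length $\eta$. By goodness they contribute $O(\eta^{1/2})$. We have thus reached earlier words.

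\step{3}{The word has no factors.}
For $k=0$ it is constant. For $k\ge1$, use \eqref{approx-curve} to replace the average in $n_1$ by $\rho_\omega((\kappa_{K_0})_\lambda)$. Expand this kernel as in Step 2. The result is a combination of words in $k-1$ variables.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Theorem \ref{thm-max} and density, we may assume that $f\in L^2(X)$ and $f\ge0$. Take $b=2^{1/M}$ and $I=(0,1]^k$, and let $A'_jf$ be the word \eqref{word} without factors. Apply Proposition \ref{prop-words} to each ordering of the variables. All $k!$ regions contain the diagonal $j_1=\cdots=j_k$, so the limits agree. Hence $A_j'f$ converges almost everywhere as $\min j_i\to\infty$. The limit $f^*$ does not depend on $M$, since it is attained along dyadic cubes.

If $b^{j_i}\le N_i<b^{j_i+1}$ for all $i$, then
\[
b^{-k}A'_jf\le A_Nf\le b^kA'_{j+(1,\ldots,1)}f.
\]
So the lower and upper limits of $A_Nf$ lie between $b^{-k}f^*$ and $b^kf^*$ almost everywhere. Letting $M\to\infty$ finishes the proof.
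\end{proof}

\appendix

\section{Weights and point counts}\label{appendix}

We use the following published facts. Sheaves are $\overline\QQ_\ell$-sheaves over $\FF_p$, where $\ell\ne p$ is a prime, and we fix an embedding of $\overline\QQ_\ell$ in $\mathbb C$. We write $q=p^v$, and $t_{\mathcal F}$ for the trace function of $\mathcal F$ on $\FF_q$-points.
\begin{enumerate}
\item\label{fact-zeta} The number of $\FF_q$-points of an affine variety over $\FF_p$ is a finite sum of terms $\pm z^v$ (Dwork \cite{Dwo}). The number of terms is bounded in terms of the number of variables and the number and degrees of the equations, independently of $p$ (Bombieri \cite{Bom}).
\item\label{fact-mixed} For a morphism $F$, the size of the fibres is the trace function of $\sum_i(-1)^iR^iF_!\overline\QQ_\ell$. These sheaves are constructible and mixed, with integer weights \cite[3.3.1]{Del}. An irreducible lisse mixed sheaf on a smooth connected variety is pure \cite[3.4.1]{Del}.
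\item\label{fact-top} Let $\mathcal H$ be lisse and pure of weight $0$ on a smooth variety $U$ of dimension $D$. Then $q^{-D}\sum_{U(\FF_q)}t_{\mathcal H}$ equals, up to $O(q^{-1/2})$, the trace of the $v$-th power of Frobenius on $H_c^{2D}(\overline U,\mathcal H)(D)$ \cite[3.3.4]{Del}. This space consists of the coinvariants of $\mathcal H$ under the geometric fundamental groups of the components of $\overline U$.
\end{enumerate}

\begin{lem}\label{lem-weights}
Let $F$ be a polynomial map between affine spaces over $\FF_p$, and let $c\in\ZZ$. For an $\FF_q$-point $z$ put $t(z)=\#F^{-1}(z)(\FF_q)-q^c$. Then
\[
\limsup_{v\to\infty}\Bigl(\sum_z|t(z)|^2\Bigr)^{1/v}\in p^\ZZ\cup\{0\}.
\]
\end{lem}

\begin{proof}
By \eqref{fact-mixed}, the target splits into finitely many smooth connected strata on each of which $t=\sum n_{\mathcal F}t_{\mathcal F}$. Here the $n_{\mathcal F}$ are non-zero integers, and the $\mathcal F$ are pairwise non-isomorphic irreducible lisse sheaves, pure of integer weights. The strata make non-negative contributions, so it is enough to treat one stratum $U$ on which the sum is not empty. Let $D$ be its dimension, and let $w$ be the largest weight that occurs.

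If $\mathcal F$ and $\mathcal G$ have weight $w$, then $t_{\mathcal F}\overline{t_{\mathcal G}}=q^wt_{\mathcal F\otimes\mathcal G^\vee}$. By \eqref{fact-top}, the sequence $q^{-w-D}\sum_Ut_{\mathcal F}\overline{t_{\mathcal G}}$ is bounded, and its Ces\`aro mean in $v$ is the multiplicity of the eigenvalue $1$ of Frobenius on the geometric coinvariants. The sheaf $\mathcal F\otimes\mathcal G^\vee$ is semisimple, being a tensor product of irreducible representations in characteristic zero. So this multiplicity is $\dim\operatorname{Hom}(\mathcal G,\mathcal F)$.

The sheaves of smaller weight contribute $O(q^{-1/2})$ after the same normalization. Hence $q^{-w-D}\sum_U|t|^2$ is bounded, and its Ces\`aro mean is the sum of $n_{\mathcal F}^2$ over the sheaves of weight $w$, which is positive. The upper limit for this stratum is therefore $p^{w+D}$.
\end{proof}

\end{document}
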